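\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\al}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\n}{\nabla}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Second-order motion and bound states of spiral waves in the complex Ginzburg--Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For small twist $q$, two spiral waves of the complex Ginzburg--Landau equation at a distance of order $e^{\pi/2q}$ move, to leading order, at right angles to their line of centres. Using matched asymptotic expansions we obtain the next term of the law of motion for any number of one-armed spirals. It gives the radial velocity of a pair in closed form. Like spirals repel, whereas opposite spirals attract below a unique critical distance and repel above it. We then prove that for every sufficiently small $q\ne0$ the full equation in the plane has a steadily translating pair of opposite spirals at this distance, and we determine its speed and frequency. This disproves the prediction that there are no bound states for small $q$.
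\end{abstract}

\section{Introduction}

Oscillatory media near a Hopf bifurcation are described by the complex Ginzburg--Landau equation $\Psi_t=\Psi-(1+ia)|\Psi|^2\Psi+(1+ib)\Delta\Psi$; see \cite{AK}. When $1+ab>0$, removing the factor $e^{-iat}$ and rescaling space and time gives
\begin{equation}\label{CGL}
(1-ib)\psi_t=\Delta\psi+(1+iq)(1-|\psi|^2)\psi,\qquad q=\frac{a-b}{1+ab}.
\end{equation}
We fix $b$ and take $0<q\ll1$. Negative $q$ follows by complex conjugation. We identify the plane with $\mathbb C$, so that $x\cdot y=\re(\bar xy)$ and $x^\perp=ix$.

For $q=0$ the zeros of $\psi$ are vortices, which repel or attract according as their winding numbers agree or differ \cite{Neu}. For $q>0$ they emit spiral waves. A single one-armed spiral has wavenumber asymptotic to $\al_0/q$, where
\[
\al_0=2e^{c_1-\gamma-\pi/2q},
\]
$\gamma$ is Euler's constant and $c_1$ is defined in \eqref{c1}. This formula is due to Hagan \cite{Hagan} and was proved in \cite{ABS}.

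Aguareles and Chapman \cite{AC}, following their letter with Witelski \cite{ACW08}, derived laws of motion for $N$ spirals with centres $x_j$ and winding numbers $n_j=\pm1$. These were extended to bounded domains in \cite{ACW20}. At the \emph{canonical separation} $|x_j-x_k|\asymp1/\al_0$ their law is
\begin{equation}\label{lead}
\dot x_j\sim V_j^0=\frac{2qn_j\al}{\beta_j}\sum_{k\ne j}\beta_kK_1(z_{jk})\be_{jk}^\perp,
\qquad
\mu\beta_j=\sum_{k\ne j}\beta_kK_0(z_{jk}).
\end{equation}
Here $K_m$ is the modified Bessel function, $z_{jk}=\al|x_j-x_k|$, $\be_{jk}=(x_j-x_k)/|x_j-x_k|$ and $\mu=\log(\al/\al_0)$. The second system determines $\al$ and, up to a common factor, the positive weights $\beta_j$.

Under \eqref{lead} the distance $d$ between two spirals is constant, so the fate of a pair is decided at the next order. That order is not given in \cite{AC}. The authors report in their Section 6.1 that their calculations point to a radial velocity of one sign, and hence to no bound states for small $q$. Non-existence had been argued earlier by Pismen and Nepomnyashchy \cite{PN}, who extended work of Biktashev \cite{Bik}; errors in \cite{PN} are discussed in \cite{ACW20}. For $d\gg1/\al_0$, Aranson, Kramer and Weber \cite{AKW} found bound states only for $q$ above about $0.845$. Below that value they found repulsion regardless of charge. Together with short-range attraction this suggests a crossover for opposite charges (see also \cite{AK}), but their expansion does not reach the canonical separation.

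We obtain two results. The first is the law of motion \eqref{law}, which includes the $O(q^2\al)$ term for any $N$. For a pair it gives
\begin{equation}\label{radial}
\dot d=4q^2\al\left[\frac{K_1}{2}-\frac{K_0}{z}+n_1n_2\Big(J+K_0K_1+\frac{K_0}{z}\Big)+O(q)\right],
\end{equation}
with all functions evaluated at $z=\al d$ and
\begin{equation}\label{J}
J(z)=\int_z^\infty\frac{K_0(s)K_1(s)}{s}\,ds=K_0K_1-z(K_1^2-K_0^2).
\end{equation}
For opposite charges the leading term changes sign exactly once. The second result is a theorem: at the corresponding separation, \eqref{CGL} has an exact travelling pair. We know of no earlier existence proof for a bound pair of spirals of \eqref{CGL} in the plane.

Section \ref{core} proves two lemmas on the spiral core. Section \ref{canon} derives the law of motion. Like \eqref{lead}, this time-dependent law is a formal asymptotic result, although the two lemmas of that section are proved. Section \ref{bound} proves the existence theorem and uses none of the formal steps. We take $b=0$ until the appendix.

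\section{The core of a drifting spiral}\label{core}

A solution $\psi=e^{i\omega t}u(x-Vt)$ satisfies
\begin{equation}\label{TW}
\mathcal F(u):=\Delta u+V\cdot\n u+(1+iq)(1-|u|^2)u-i\omega u=0 .
\end{equation}
Where $u\neq0$ we write $u=\exp((1+iq)A+i\Theta)$ with $A,\Theta$ real. Then $\mathcal F(u)/u=(1+iq)\cA+i\cP$, where
\begin{align}
\cA&=\Delta A+|\n A|^2-|\n\Theta+q\n A|^2+V\cdot\n A+1-e^{2A},\label{A}\\
\cP&=\Delta\Theta+V\cdot\n\Theta+q|\n\Theta|^2-\omega+(1+q^2)\n A\cdot(2\n\Theta+q\n A).\label{P}
\end{align}
Throughout, $(r,\phi)$ are polar coordinates, $\ell=\log(2+r)$, and $\zeta$ is a smooth radial function equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. Constants are independent of $q$.

Let $W=F(r)e^{i\phi}$ be the vortex for $q=0$. Its profile is increasing, vanishes linearly at $0$, and satisfies $1-F^2=r^{-2}+O(r^{-4})$ and $F'=O(r^{-3})$ at infinity; see \cite{DJM}. The profile equation gives $rF^2(1-F^2)=rF'^2+F^2/r-(rFF')'$. Hence
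\begin{equation}\label{c1}
c_1:=\lim_{r\to\infty}\Big[\int_0^rsF^2(1-F^2)\,ds-\log r\Big]
=\lim_{r\to\infty}\Big[\int_0^r\Big(sF'^2+\frac{F^2}{s}\Big)ds-\log r\Big].
\end{equation}
The first integral fixes the wavenumber and the second fixes the mobility of the core. Their equality is the reason that no core constant appears in the bracket in \eqref{radial}.

\subsection{The stationary core}

We need the resummed inner phase of \cite{Hagan,AC} with error bounds.

\begin{lemma}\label{Lrad}
Let $\rho_1=e^{2\pi/5q}$. For small $q$ there are $r_0=e^{-c_1}+O(q)$ and a solution $U$ of \eqref{TW} with $V=0$, $\omega=0$ in $r<\rho_1$, such that $U-W=O(q)$ in $C^2(\{r\le2\})$. For $1\le r<\rho_1$ we have $U=\exp((1+iq)A_U+i\Theta_U)$, where
\[
\Theta_U=\Theta_c+\vartheta,\qquad \Theta_c=\phi+q^{-1}\log\cos\delta,\qquad\delta=q\log(r/r_0),
\]
\begin{gather*}
|A_U-\log F|+|\n(A_U-\log F)|\le Cq^2\ell^2r^{-2},\qquad|\Delta A_U|\le Cr^{-2},\\
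|\vartheta|+r|\n\vartheta|+r^2|\Delta\vartheta|\le Cq\ell/r .
\end{gather*}
\end{lemma}

\begin{proof}
For $U=f(r)\exp(i\phi+i\int_0^rp(s)\,ds/s)$ the equations are
\begin{equation}\label{fp}
f''+\frac{f'}r-\frac{1+p^2}{r^2}f+(1-f^2)f=0,\qquad p=-\frac q{f^2}\int_0^rsf^2(1-f^2)\,ds .
\end{equation}
Consider the closed convex set of $p\in C[0,\rho_1]$ with $|p|\le r\tan(qC_0)$ for $r\le1$ and $|p|\le\tan(q(C_0+\log r))$ for $r\ge1$. Extend $p$ by zero. For fixed $C_0$ and small $q$ we have $|p|\le 7/2$ and $p=O(q\ell)$. With $f=Fe^\xi$ the first equation becomes
\[
\xi''+\Big(\frac1r+\frac{2F'}F\Big)\xi'-2F^2\xi=\frac{p^2}{r^2}-\xi'^2+F^2(e^{2\xi}-1-2\xi).
\]
The homogeneous equation has one solution that is bounded at $0$ and grows like $r^{-1/2}e^{\sqrt2r}$, and one that is of order $r^{-2}$ at $0$ and decays like $r^{-1/2}e^{-\sqrt2r}$ \cite[Section 2]{DJM}. Variation of constants and the contraction principle give a solution, continuous in $p$, with
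\begin{equation}\label{xi}
|\xi|+|\xi'|\le C(C_0)\,q^2\ell^2(1+r)^{-2}.
\end{equation}

Let $\tilde p$ be the right side of the second equation in \eqref{fp}. By the first equation,
\[
f^2\tilde p=qrff'-q\int_0^r\Big(sf'^2+\frac{f^2(1+p^2)}s\Big)ds .
\]
Thus $|\tilde p|\le Cqr^2$ for $r\le1$, while for $r\ge1$
\[
|\tilde p|\le q\int_1^r(1+p^2)\frac{ds}s+Cq\le\tan(q(C_0+\log r))-\tan(qC_0)+Cq .
\]
Once $q$ is small, $C$ does not depend on $C_0$. For $C_0>C$ the compact map $p\mapsto\tilde p$ therefore preserves the set, and Schauder's theorem solves \eqref{fp}. The bounds on $A_U=\log f$ follow from \eqref{xi} and \eqref{fp}. The $C^2$ bound follows from elliptic regularity.

Put $y=r\partial_r\Theta_U=p-qrf'/f$. For $r\ge1$, the equation $\cP=0$ gives $ry'+q(1+y^2)=O(q\ell/r)$. Choose $r_0$ so that $\arctan y+\delta$ vanishes at $\rho_1$. Integration gives $\arctan y+\delta=O(q\ell/r)$. Since $y$ is bounded, $r\vartheta'=y+\tan\delta=O(q\ell/r)$, and the equation for $y$ then bounds $\Delta\vartheta$. Multiplying $U$ by a constant $e^{iO(q)}$ makes $\vartheta(\rho_1)=0$, which bounds $\vartheta$. Finally, at $r=q^{-2}$, \eqref{c1}--\eqref{xi} give $\arctan y=-q(\log r+c_1+O(q))$. This determines $r_0$.
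\end{proof}

\subsection{Solvability condition}

Let $\cL w=\Delta w+(1-F^2)w-2\re(\bar Ww)W$. For any complex function write $w=W(w_1+iw_2)$ with $w_1,w_2$ real. Then
\begin{equation}\label{L}
\begin{aligned}
(\cL w)_1&=\Delta w_1-2F^2w_1+2\n\log F\cdot\n w_1-2\n\phi\cdot\n w_2,\\
(\cL w)_2&=\Delta w_2+2\n\log F\cdot\n w_2+2\n\phi\cdot\n w_1 .
\end{aligned}
\end{equation}
Define the spaces $\cY$ and $\cX$ by the norms
\begin{align*}
\|p\|_\cY&=\sup_{r<2}|p|+\sup_{r\ge2}\big(r^{3/4}|p_1|+r^{3/2}|p_2|\big),\\
\|w\|_\cX&=\sup_{r<2}\big(|w|+|\n w|+|\Delta w|\big)+\sup_{r\ge2}r^{3/4}\big(|w_1|+|\n w_1|+|\Delta w_1|\big)\\
&\quad+\sup_{r\ge2}r^{-1/2}\big(|w_2|+r|\n w_2|+r^2|\Delta w_2|\big).
\end{align*}
Put $\langle p,w\rangle=\re\int p\bar w$. We use the Fredholm alternative of del Pino, Felmer and Kowalczyk \cite{DFK}, restated in \cite[Section 1]{DJM}, in the following special case. If $p\in L^2$ has compact support and is orthogonal to $iW$, $\partial_1W$ and $\partial_2W$, then $\cL w=p$ has a solution with
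\[
\|w\|_{\mathcal H}^2=\int|\n w|^2+(1-F^2)|w|^2+(\re\bar Ww)^2<\infty .
\]

Fix a unit vector $\hat v$, and for $\lambda\in\mathbb C$ put
\begin{equation}\label{theta}
\theta_\lambda=(\lambda\hat v)\cdot x+\tfrac12(\log r+c_1)\,\hat v^\perp\cdot x,
\qquad\text{so that}\quad\Delta\theta_\lambda+\hat v\cdot\n\phi=0 .
\end{equation}
The case $Q=0$ of the next lemma corresponds to the classical mobility calculation \cite{Neu,PR}.

\begin{lemma}\label{Llin}
There is an affine map $Q\mapsto(w,\lambda)$ from $\cY$ to $\cX\times\mathbb C$ such that
\begin{equation}\label{inner}
\cL(w+iW\zeta\theta_\lambda)+\hat v\cdot\n W+Q=0,
\end{equation}
with $\|w\|_\cX\le C(1+\|Q\|_\cY)$ and $|\lambda+i/4|\le C\|Q\|_\cY$. Bounded weak-$*$ convergence of $Q$ implies convergence of $\lambda$, and of $w$ in $C^1_{\rm loc}$.
\end{lemma}

\begin{proof}
By \eqref{L} and \eqref{theta}, $p=\cL(iW\zeta\theta_\lambda)+\hat v\cdot\n W+Q$ lies in $\cY$. Pair it with $\be\cdot\n W$ on a disc of large radius $r$, where $\be$ is any vector. By Green's identity the first term contributes
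\[
F^2\int_0^{2\pi}(\be\cdot\be_\phi)\Big(\partial_r\theta_\lambda+\frac{\theta_\lambda}r\Big)d\phi
=2\pi\be\cdot(\lambda\hat v)^\perp-\pi\be\cdot\hat v\,(\log r+c_1+\tfrac12)+o(1).
\]
By \eqref{c1} the second contributes $\pi\be\cdot\hat v(\log r+c_1)+o(1)$. Therefore
\begin{equation}\label{solv}
\langle p,\be\cdot\n W\rangle=2\pi\be\cdot\big((\lambda+i/4)\hat v\big)^\perp+\langle Q,\be\cdot\n W\rangle .
\end{equation}
Choose $\lambda$ to make this vanish for all $\be$. It remains to solve $\cL w=-p$.

For data in $\cY$ supported in $r\ge r_1$, invert $\Delta-2$ on the first component by its decaying kernel. Invert $\Delta$ on the second by the kernel $(2\pi)^{-1}\log(|x-y|/|y|)$. After multiplication by $\zeta$, this maps into $\cX$ with a bound independent of $r_1\ge2$. On $r\ge r_1$ the other terms of \eqref{L} have norm $O(r_1^{-1/4})$ from $\cX$ to $\cY$. For a large fixed $r_1$, a Neumann series thus gives $w'\in\cX$ such that $p'=p+\cL w'$ is supported in $r\le r_1$.

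The function $p'$ is still orthogonal to $\n W$, because the boundary terms for an element of $\cX$ are $O(r^{-1/2})$. Let $w^0=iW\int_0^r\zeta\,ds/(sF^2)\in\cX$. Then $\cL w^0=iW\zeta'/(rF^2)$ has compact support, is orthogonal to $\n W$, and has pairing $2\pi$ with $iW$. Adding a multiple of $w^0$ to $w'$ makes $p'$ orthogonal to $iW$ too.

Let $w''$ be the solution of $\cL w''=-p'$ of least $\mathcal H$ norm. It depends linearly on $p'$, and boundedly by the closed graph theorem. The functions $w''_1$, $\n w''_1$, $\n w''_2$ and $w''_2/r$ are square integrable on $r>1$. Only derivatives of the second component occur in \eqref{L}, so interior estimates bound the first three pointwise. Then $(\Delta-2)w_1''=O(1/r)$, which gives $|w''_1|+|\n w''_1|=O(1/r)$. Hence $\Delta w''_2=O(r^{-2})$, and estimates on discs of radius $r/2$ bound $|w''_2|+r|\n w''_2|$. So $w=w'+w''$ obeys the stated bound.

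Each step respects bounded weak-$*$ limits, and local $W^{2,4}$ bounds turn this into $C^1_{\rm loc}$ convergence.
\end{proof}

\section{Second-order interaction at the canonical separation}\label{canon}

\subsection{Outer region}

Away from the cores the phase of $\psi$ satisfies $\chi_t=\Delta\chi+q|\n\chi|^2$, up to terms exponentially small in $q$. As in \cite{PN,AC} we put $h=e^{q\chi}$, so that $h_t=\Delta h$. Let $(r_k,\phi_k)$ be polar coordinates about $x_k$. We remove the multivaluedness of $h$ by writing
\[
h=g\exp\Big(q\Phi+\int\al^2dt\Big),\qquad\Phi=\sum_kn_k\phi_k,
\]
with $\al(t)$ given by \eqref{lead}. Lengths are of order $1/\al$ and time derivatives are of order $q\al^2$. With relative error $O(q^2)$, therefore,
\begin{equation}\label{geq}
(\Delta-\al^2)g=\partial_tg^0-2q\n\Phi\cdot\n g^0,\qquad g^0=\sum_k\beta_kK_0(\al r_k).
\end{equation}
The last term describes the wave of one spiral passing the winding of another. The next lemma evaluates its effect.

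\begin{lemma}\label{LLam}
For $j\ne k$ the equation $(\Delta-\al^2)\Lambda_{jk}=-2\n\phi_j\cdot\n K_0(\al r_k)$ has a unique bounded solution on $\mathbb C\setminus\{x_j,x_k\}$. With the origin at $x_j$ and $z=z_{jk}$, as $r\to0$,
\begin{align}
\Lambda_{jk}&=\al\,\be_{jk}^\perp\cdot x\,\big[K_1(z)(1+K_0(\al r))-K_0(z)/z\big]+o(r),\label{Lam1}\\
\Lambda_{kj}&=\al\,\be_{jk}^\perp\cdot x\,\big[J(z)-K_0(\al r)/z\big]+o(r).\label{Lam2}
\end{align}
\end{lemma}

\begin{proof}
Uniqueness follows from removability of point singularities and the maximum principle. Scale so that $\al=1$, and use Cartesian coordinates $(x,y)$ with $x_j=(0,0)$ and $x_k=(z,0)$. The double-layer potential
\[
D=-\int_0^\infty K_0(z+s)\,\partial_yK_0\big(\sqrt{(x+s)^2+y^2}\big)\,ds
\]
is bounded and odd in $y$. Across the negative axis it jumps by $2\pi K_0(r_k)$ and has continuous normal derivative. The function $\phi K_0(r_k)$, with $|\phi|<\pi$, has the same jumps. Hence $\Lambda_{jk}=D-\phi K_0(r_k)$.

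The identities $K_0'=-K_1$ and $(sK_1)'=-sK_0$ give
\begin{multline*}
\frac d{ds}\Big\{(z+s)\big[K_0(z+s)K_1(x+s)-K_1(z+s)K_0(x+s)\big]\Big\}\\
=(x-z)\frac{K_0(z+s)K_1(x+s)}{x+s}.
\end{multline*}
So for $x>0$
\[
D_y(x,0)=\int_0^\infty\frac{K_0(z+s)K_1(x+s)}{x+s}\,ds=\frac{z\,[K_0(z)K_1(x)-K_1(z)K_0(x)]}{z-x}.
\]
Letting $x\to z$ proves \eqref{J}. It also shows that $\Lambda_{jk}=y[J(z)-K_0(r_k)/z]+o(r_k)$ near $x_k$, which is \eqref{Lam2} with the indices exchanged.

Near the origin $\Delta\Lambda_{jk}=2K_1(z)y/r^2+O(1)$. Thus $\Lambda_{jk}-K_1(z)y\log r$ is $C^1$ and odd in $y$. Its gradient at the origin is found from
\[
\partial_y\Lambda_{jk}(x,0)=D_y(x,0)-\frac{K_0(z-x)}x=\frac{K_0(z)}z-K_1(z)(1+K_0(x))+o(1).
\]
Since $\be_{jk}^\perp=(0,-1)$, this is \eqref{Lam1}.
\end{proof}

The other terms of \eqref{geq} are integrated using $(\Delta-\al^2)(xK_0(\al r))=2\n K_0(\al r)$ and the first two $\al^2$-derivatives of $(\Delta-\al^2)K_0(\al r)=0$. The result is
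\begin{equation}\label{g}
g=\sum_kg_k+T+q\sum_{k\ne m}n_k\beta_m\Lambda_{km},
\end{equation}
where
\begin{align*}
g_k&=\big[\hat\beta_k-\tfrac12\beta_kV_k^0\cdot(x-x_k)\big]K_0(\al r_k),\\
T&=\frac1{4\al}\sum_k\big[\beta_k\dot\al\,r_k^2K_2(\al r_k)-2\dot\beta_k\,r_kK_1(\al r_k)\big].
\end{align*}
The corrected weights $\hat\beta_k=\beta_k+O(q)$ are still to be found. The dots are derivatives along the leading-order motion \eqref{lead}.

\subsection{Asymptotic matching}

\subsubsection{Outer limit of the inner}

Put the origin at the centre of a spiral with winding number $n$ and velocity $V$. In the moving frame $e^{V\cdot x/2}h$ is harmonic, apart from terms of order $r^2$, and it gains a factor $e^{2\pi qn}$ on each circuit. Lemma \ref{Lrad} fixes its radial part. To first order in $r$, and to all orders in $q\log r$,
\begin{equation}\label{hin}
h\propto e^{qn\phi-V\cdot x/2}\re\big[(1+\bar Bx)e^{-in\delta}\big]
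\end{equation}
for some $B\in\mathbb C$. The corresponding perturbation of the phase is
\[
q^{-1}\big[B-\tfrac12V+n\tan\delta\,B^\perp\big]\cdot x .
\]
Take $n=1$, $\hat v=V/|V|$ and $B=(\frac12+q\lambda)V$. As $q\to0$ this perturbation becomes $|V|\theta_\lambda$, so \eqref{solv} requires $\lambda=-i/4+O(q)$. Reflection gives the case $n=-1$, and thus
\[
B=\tfrac12V\big(1-\tfrac12iqn+O(q^2)\big).
\]

Let $\sigma=-\log(\al_0r/2)-\gamma$, which is $O(1)$ in the outer region. Then $\delta=\pi/2-q\sigma+O(q^2)$. When \eqref{hin} is expanded the terms in $\sigma V\cdot x$ cancel. With relative error $O(q^2)$ we are left with
\begin{equation}\label{outin}
e^{-qn\phi}h\propto\sigma+\Big(\frac{n}{2q}V^\perp+\frac14V\Big)\cdot x .
\end{equation}

\subsubsection{Inner limit of the outer}

Collect the terms of \eqref{g} that are $C^1$ at $x_j$ into
\begin{equation}\label{G}
G_j=\sum_{k\ne j}g_k+T+q\sum_{\substack{k,m\ne j\\k\ne m}}n_k\beta_m\Lambda_{km}.
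\end{equation}
Near $x_j$ we have $K_0(\al r)\sim\sigma-\mu$. Multiply \eqref{g} by $e^{q(\Phi-n_j\phi_j)}$ and apply Lemma \ref{LLam}. The terms in $\sigma x$ cancel by \eqref{lead}, and we find
\begin{multline}\label{inout}
e^{-qn_j\phi_j}h\propto\hat\beta_j(\sigma-\mu)+G_j(x_j)+\Big(\n G_j(x_j)+\frac{\beta_j}2V_j^0\Big)\cdot x\\
+q\al\sum_{k\ne j}\Big[n_k\beta_j\Big(J(z_{jk})+\frac\mu{z_{jk}}\Big)-n_j\beta_k\frac{K_0(z_{jk})}{z_{jk}}\Big]\be_{jk}^\perp\cdot x .
\end{multline}

\subsection{Law of motion}

Comparing the constant terms of \eqref{outin} and \eqref{inout} gives
\begin{equation}\label{weights}
G_j(x_j)=\mu\hat\beta_j,\qquad j=1,\dots,N.
\end{equation}
This is a linear system for $\hat\beta$. Its matrix is the symmetric matrix in \eqref{lead}, whose kernel is spanned by $\beta$ by the Perron--Frobenius theorem. The single compatibility condition fixes, through $T$, the growth rate of the common factor of the $\beta_j$. The remaining freedom in $\hat\beta$ only rescales $g$.

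Comparing the linear terms gives the law of motion
\begin{equation}\label{law}
\begin{split}
\dot x_j={}&-\frac{2qn_j}{\hat\beta_j}\n G_j(x_j)^\perp
+2q^2\al\sum_{k\ne j}n_jn_k\Big(J(z_{jk})+\frac\mu{z_{jk}}\Big)\be_{jk}\\
&+2q^2\al\sum_{k\ne j}\frac{\beta_k}{\beta_j}\Big(\frac{K_1(z_{jk})}2-\frac{K_0(z_{jk})}{z_{jk}}\Big)\be_{jk}+O(q^3\al).
\end{split}
\end{equation}
Its leading part is \eqref{lead}. For $N\ge3$ the last sum in \eqref{G} is a three-body interaction.

\subsubsection{Law of motion for two spirals}

For a pair, $\mu=K_0(z)$ and $\hat\beta_1=\hat\beta_2=\beta_1=\beta_2$, and $T$ vanishes to this order. Since $V_2^0=-2qn_2\al K_1\be_{12}^\perp$,
\[
\n G_1(x_1)=\beta_1\al\big(-K_1\be_{12}+qn_2K_0K_1\be_{12}^\perp\big).
\]
Substitution in \eqref{law} leaves the tangential velocity unchanged and gives the radial velocity \eqref{radial}. That is,
\begin{equation}\label{pair}
\dot d\sim4q^2\al\times
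\begin{cases}\frac12K_1+J+K_0K_1,&n_1=n_2,\\ K_1M,&n_1=-n_2,\end{cases}
\qquad M=\frac12-K_0-\frac{2K_0}{zK_1}-\frac J{K_1}.
\end{equation}
The first expression is positive for all $z$, but the second is not.

\begin{lemma}\label{LM}
We have $M'>0$ on $(0,\infty)$, $M(0+)=-\infty$ and $M(\infty)=\frac12$. Hence $M$ has exactly one zero $z_*$, and it is simple.
\end{lemma}

\begin{proof}
We have $K_0'<0$ and $(zK_1/K_0)'=z(K_1^2-K_0^2)/K_0^2>0$. The ratio $J'/K_1'=(z/K_1+1/K_0)^{-1}$ decreases to zero. Since $J$ and $K_1$ vanish at infinity, the monotone form of l'H\^opital's rule shows that $J/K_1$ also decreases to zero. The limits follow from $K_0(0+)=\infty$, $K_0(\infty)=0$ and $K_0<K_1$.
\end{proof}

Tabulated values of $K_0$ and $K_1$ give $z_*\approx3.7$. This value is not used below.

\section{Existence of a bound state}\label{bound}

\begin{theorem}
Fix $b\in\mathbb R$ and put $\al_*=\al_0e^{K_0(z_*)}$. For all sufficiently small $q>0$, equation \eqref{CGL} has a smooth bounded solution $\psi=e^{i\Omega t}\psi_*(x-V_*t)$ in the plane with exactly two zeros, of winding numbers $+1$ and $-1$. The profile $\psi_*$ is even about a line parallel to $V_*$, and the zeros are mirror images in this line. Their distance $d_*$, the speed and the frequency satisfy
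\[
d_*=\frac{z_*}{\al_*}(1+O(q)),\quad|V_*|=2q\al_*K_1(z_*)(1+O(q)),\quad\Omega=\frac{\al_*^2}q(1+O(q)).
\]
For all sufficiently large $|x|$, $\arg\psi_*=-(\al_*/q)(1+O(q))|x|$.
\end{theorem}

We solve \eqref{TW} by gluing inner and outer solutions, in the spirit of \cite{PRiv,DKM}. A difficulty is that the phase grows linearly at infinity. We deal with this by placing the whole outer error in a bounded potential $E$ in the linear equation for $g$. Harnack's inequality then controls the phase gradient, and no decay estimates are needed.

\subsection{Outer region}

We use $X=x/d$ and $R=|X|$, with the spirals at $X=0$ and $X=1$. \emph{Even} means invariant under $X\mapsto1-\bar X$, and even functions are described on $\re X\le\frac12$. Let $\Phi=\arg X-\arg(1-X)$, and consider
\begin{equation}\label{AB}
(\n+q\n\Phi)^2g=(z^2+E)g\qquad\text{in }\mathbb C\setminus\{0,1\}.
\end{equation}

\begin{lemma}\label{Lout}
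Let $z$ be near $z_*$, let $E$ be real and even, and let $q$ and $\|E\|_\infty$ be small. Then \eqref{AB} has a unique real even solution, bounded at infinity, such that near $0$
\begin{equation}\label{loc}
e^{q(\Phi-\phi)}g=-\frac{\sin(q\log R)}q+\nu\cos(q\log R)+\re(\bar PXR^{-iq})+O(R^{3/2})
\end{equation}
for some $\nu\in\mathbb R$ and $P\in\mathbb C$, the remainder having gradient $O(R^{1/2})$. These bounds are uniform. With errors measured in $C^1$ with respect to $z$,
\begin{align}
\nu&=K_0(z)-\log(z/2)-\gamma+O(q+\|E\|_\infty),\label{nu}\\
P&=zK_1(z)\big[1-iq\big(\nu+\tfrac12+M(z)\big)\big]+O(q^2+\|E\|_\infty).\label{Pexp}
\end{align}
\end{lemma}

\begin{proof}
Let $\hat R=\min(R,1)$. Let $\cY_o$ consist of the even functions that are $O(\hat R^{-1/2})$. Let $\cX_o$ consist of the even $\tilde g$ with $\tilde g=O(\hat R^{3/2})$, $\n\tilde g=O(\hat R^{1/2})$ and $\Delta\tilde g\in\cY_o$. Both carry the corresponding supremum norms.

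Multiply the three explicit terms of \eqref{loc} by $e^{-q(\Phi-\phi)}$ and by a cutoff equal to $1$ near $0$ and supported in $R<\frac14$. Extend evenly and add $\tilde g\in\cX_o$. Each explicit term becomes harmonic on multiplication by $e^{q\phi}$. Its residual in \eqref{AB}, and each $q$-derivative of that residual, thus grows at most like a power of $|\log R|$. Also $|\n\Phi|\le C/\hat R$. So \eqref{AB} is an inhomogeneous linear equation for $(\nu,P,\tilde g)$, with values in $\cY_o$, which depends smoothly on $(q,z,E)$.

At $q=0$, $E=0$ its operator is invertible. Indeed, $(\Delta-z^2)^{-1}$ maps $\cY_o$ to bounded $C^1$ functions whose gradient differs from its value at $0$ by $O(\hat R^{1/2})$. This gives existence, uniqueness and smooth dependence for small $q$ and $E$.

At $q=0$, $E=0$ the solution is $K_0(zR)+K_0(z|X-1|)$, which gives \eqref{nu} and $P=zK_1(z)$. There $\partial_qg$ is bounded and solves $(\Delta-z^2)\partial_qg=-2\n\Phi\cdot\n g$. By Lemma \ref{LLam} with $\al=z$, it equals $\Lambda_{12}-\Lambda_{21}$. Since $K_0(zR)=-\log R+\nu-K_0(z)+o(1)$,
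\[
\partial_qg=\im X\,\big[(1+zK_1)\log R-\nu+2K_0+zJ+zK_1(K_0-\nu-1)\big]+o(R).
\]
On the other hand $\Phi-\phi=\im X+O(R^2)$, so differentiating \eqref{loc} gives
\[
\partial_qg=\partial_q\nu+\partial_qP\cdot X+\im X\,\big[(1+zK_1)\log R-\nu\big]+o(R).
\]
Hence $\partial_qP=i[2K_0+zJ+zK_1(K_0-\nu-1)]=-izK_1(\nu+\frac12+M)$.
\end{proof}

\subsection{Matching}\label{match}

Put $\e=e^{-\pi/8q}$. Let $\mathcal K$ be the set of triples $(Q,E,S)$ with
\begin{equation}\label{K}
\|Q\|_\cY\le q^{1/2},\qquad\|E\|_\infty\le\e^{1/4},\qquad\|S\|_\infty\le q^{-3}\e^6,
\end{equation}
where $E$ and $S$ are real even functions of $X$ that vanish for $R<\e$. The three functions will be the errors in the core, in the outer phase and in the outer amplitude. Given such a triple, take $(w,\lambda)$ from Lemma \ref{Llin} with $\hat v=-i$. For $z$ near $z_*$ take $(g,\nu,P)$ from Lemma \ref{Lout}, and set
\begin{equation}\label{par}
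\begin{gathered}
\tilde\nu=\frac{\arctan(q\nu)}q,\qquad d=r_0e^{\pi/2q-\tilde\nu},\qquad B=-\frac{iq}d\cos(q\tilde\nu)e^{iq\tilde\nu}P,\\
V=\frac{2B}{1+2q\lambda},\qquad q\omega=\frac{z^2}{d^2}-\frac{|V|^2}4 .
\end{gathered}
\end{equation}
By \eqref{Pexp},
\begin{equation}\label{V}
iV=\frac{2qzK_1(z)}d\big[1-iqM(z)-2q(\lambda+i/4)+O(q^2)\big],
\end{equation}
with the error in $C^1$ with respect to $z$. By Lemma \ref{LM} there is exactly one $z$ near $z_*$ for which $iV$ is real. We fix this value. Then $V=v\hat v$ with $v>0$, and
\begin{equation}\label{z}
z=z_*+O(q+\|Q\|_\cY).
\end{equation}
We shall glue at the radius $\rho=\e d$. Note that
\[
d\asymp\e^{-4},\qquad v\asymp q\e^4,\qquad\omega\asymp\e^8/q,\qquad\rho\asymp\e^{-3},\qquad2\rho<\rho_1 .
\]

We next check that $g>0$ for $r\ge1$. The first two terms of \eqref{loc} add up to
\[
\frac{\sin(q(\tilde\nu-\log R))}{q\cos q\tilde\nu}=\frac{\cos\delta}{q\cos q\tilde\nu}.
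\]
For a small fixed $R_0$ this gives $g\ge1$ and $|\n_Xg|\le C/R$ on $1/d\le R\le2R_0$. On $R\ge R_0$ the coefficients of \eqref{AB} are bounded and $z^2+E-q^2|\n\Phi|^2\ge z^2/2$. The maximum principle for bounded solutions gives $g>0$ there. Harnack's inequality and interior estimates then give $|\n_X\log g|\le C$ on $R\ge2R_0$.

For $r\ge1$ we may therefore define
\[
\Theta_o=\Phi-\frac{V\cdot x}{2q}+\frac1q\log\big(q\cos(q\tilde\nu)\,g\big),
\]
with $\Phi$ and $g$ evaluated at $x/d$. The function $e^{i\Theta_o}$ is single-valued and even. By \eqref{AB} and \eqref{par},
\begin{equation}\label{To}
\Delta\Theta_o+V\cdot\n\Theta_o+q|\n\Theta_o|^2-\omega=\frac{E}{qd^2},\qquad|\n\Theta_o|\le\frac Cq\Big(\frac1r+\frac1d\Big).
\end{equation}

On $1\le r\le2\rho$, $\cos\delta$ is bounded below. There \eqref{loc} and \eqref{par} give
\[
\eta:=\Theta_o-\Theta_c=-\frac{V\cdot x}{2q}+\frac1q\log\Big[1+(B+\tan\delta\,B^\perp)\cdot x+O\big(q(r/d)^{3/2}\big)\Big],
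\]
and the remainder may be differentiated once. Use $B=(\frac12+q\lambda)V$, together with $q^{-1}\tan\delta=\log r+c_1+O(q\ell^2)$ and $\sec^2\delta=1+O(q\ell)$. We obtain
\begin{equation}\label{eta}
r^{-1}|\eta-v\theta_\lambda|+|\n(\eta-v\theta_\lambda)|\le Cqv\ell^2\qquad(1\le r\le2\rho).
\end{equation}
Here the remainder and the nonlinear part of the logarithm contribute $O(\e^{1/2}/d+v\e)$, which is much smaller than $qv$. Since $q\ell\le C$, we also have $|\n\eta|\le Cv\ell$. Finally, \eqref{To} and $\Delta\Theta_c+q|\n\Theta_c|^2=0$ give $\Delta(\eta-v\theta_\lambda)=O(qv)$ on $1\le r\le2$.

\subsection{The composite solution}

Let $A_o$ be the bounded solution of $(\Delta-2)A_o=S(x/d)$. It is even, and $A_o$, $\n A_o$ and $\Delta A_o$ are $O(q^{-3}\e^6)$. For $r\le\rho$ define
\[
u=\big(U+(1-\zeta)vw\big)\exp\Big\{\zeta\big[(1+iq)vw_1+i(vw_2+\eta)\big]+(1+iq)A_o\Big\}.
\]
For $r\ge2$ and $\re x\le d/2$ define $u=\exp((1+iq)A+i\Theta)$, with
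\[
A=A_o+\zeta_\rho(A_U+vw_1),\qquad\Theta=\Theta_o+\zeta_\rho(\vartheta+vw_2),\qquad\zeta_\rho=1-\zeta(x/\rho).
\]
The two definitions agree on $2\le r\le\rho$. Extend $u$ evenly. This creates no singularity, since $A=A_o$ and $\Theta=\Theta_o$ near the symmetry line.

Let $\mathcal R=\mathcal F(u)$ for $r<2$ and $\mathcal R=W(\cA+i\cP)$ for $2\le r<\rho$. Define a new triple by
\begin{equation}\label{map}
Q'=\mathbf 1_{r<\rho}(Q+\mathcal R/v),\quad E'=\mathbf 1_{r\ge\rho}(E-qd^2\cP),\quad S'=\mathbf 1_{r\ge\rho}(S-\cA),
\end{equation}
where $E'$ and $S'$ are regarded as even functions of $X$. At a fixed point of this map, $u$ solves \eqref{TW} in the whole plane. We claim that, uniformly on $\mathcal K$,
\begin{equation}\label{est}
\|Q'\|_\cY\le Cq,\qquad\|E'\|_\infty\le C\e^{1/2},\qquad\|S'\|_\infty\le Cq^{-2}\e^6 .
\end{equation}

\paragraph{The region $r<2$.}
By Lemma \ref{Lrad} and \eqref{eta}, $u-U=v(w+iW\zeta\theta_\lambda)+O(qv)$. The same holds for the gradient and the Laplacian. Using the equation for $U$ and then \eqref{inner},
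\[
\mathcal F(u)=v\big[\cL(w+iW\zeta\theta_\lambda)+\hat v\cdot\n W\big]+O(qv)=-vQ+O(qv).
\]

\paragraph{The region $2\le r<\rho$.}
Here $E=S=0$. Put $\xi=vw_1+A_o$ and $\chi_U=\Theta_U+qA_U$, so that
\[
A=A_U+\xi,\qquad\Theta=\Theta_U+\eta+vw_2=\Theta_o+\vartheta+vw_2 .
\]
Insert these in \eqref{A} and \eqref{P}, use \eqref{To}, and subtract the equations for $U$. This gives
\begin{align*}
\cA={}&\Delta\xi-2e^{2A_U}\xi+2\n A_U\cdot\n\xi-2\n\chi_U\cdot\n(\eta+vw_2+q\xi)\\
&+V\cdot\n A_U+O(v^2\ell^2),\\
\cP={}&v\Delta w_2+2(1+q^2)\big[\n A_U\cdot\n(\eta+vw_2)+\n\chi_U\cdot\n\xi\big]\\
&+2qv\n\Theta_U\cdot\n w_2+(V+2q\n\eta)\cdot\n\vartheta+O(v^2\ell r^{-1/2}).
\end{align*}
We may discard terms that are $O(qvr^{-3/4})$ in $\cA$ or $O(qvr^{-3/2})$ in $\cP$. They are of three kinds.
\begin{enumerate}[(a)]
\item The quadratic remainders have this size because $vr\le Cq\e$. So do the other two terms on the last line, because $|\n\Theta_U|\le C/r$ and $|\n\vartheta|\le Cq\ell/r^2$.
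\item Since $(\Delta-2)A_o=0$ here, the terms in $A_o$ are $O(q^{-3}\e^6/r)$. Their ratio to $qvr^{-3/2}$ is $O(q^{-5}\e^{1/2})$.
\item We have $\n\chi_U=\n\phi+O(q\ell/r)$. Replace $A_U$, $\chi_U$ and $\eta$ by $\log F$, $\phi$ and $v\theta_\lambda$, and set the remaining explicit $q$ to zero. By Lemma \ref{Lrad} and \eqref{eta}, this changes $\cA$ by $O(qv\ell^2/r)$ and $\cP$ by $O(qv\ell^2r^{-7/4})$.
\end{enumerate}
By \eqref{L} and \eqref{theta}, what remains of $\mathcal R$ is $v[\cL(w+iW\theta_\lambda)+\hat v\cdot\n W]=-vQ$. This proves the first bound in \eqref{est}.

\paragraph{The region $r\ge\rho$.}
The functions $\hat A=A-A_o$ and $\tau=\Theta-\Theta_o$ vanish for $r\ge2\rho$. By Lemmas \ref{Lrad} and \ref{Llin},
\begin{gather*}
|\hat A|+|\n\hat A|+|\Delta\hat A|\le C(\rho^{-2}+v\rho^{-3/4})\le C\e^6,\\
\rho|\n\tau|+\rho^2|\Delta\tau|\le C(\rho^{-1}+v\rho^{1/2})\le C\e^{5/2}.
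\end{gather*}
Also $|\n\Theta_o|\le C\e^3/q$ by \eqref{To}. Hence
\begin{align*}
\cA-S&=(\Delta-2)\hat A+|\n A|^2-|\n\Theta+q\n A|^2+V\cdot\n A+1+2A-e^{2A}\\
&=O(q^{-2}\e^6),\\
\cP-\frac E{qd^2}&=\Delta\tau+(V+2q\n\Theta_o+q\n\tau)\cdot\n\tau+(1+q^2)\n A\cdot(2\n\Theta+q\n A)\\
&=O(\e^{17/2}+q^{-4}\e^9).
\end{align*}
Since $d^2\asymp\e^{-8}$, this completes the proof of \eqref{est}.

\subsection{Proof of the theorem}

By \eqref{est}, the map \eqref{map} takes $\mathcal K$ into itself for small $q$. The set $\mathcal K$ is convex, and it is compact and metrisable in the weak-$*$ topology.

To check continuity, take a convergent sequence in $\mathcal K$. By Lemma \ref{Llin}, $\lambda$ converges and $w$ converges in $C^1_{\rm loc}$. Along any subsequence we may extract limits of $z$, $\nu$ and $P$, and a $C^1_{\rm loc}$ limit of $g$ away from the two centres. These limits satisfy \eqref{AB}, \eqref{loc} and $\im(iV)=0$. By uniqueness the whole sequence converges, and then so do $d$, $V$, $\omega$ and $A_o$.

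The only terms of \eqref{map} that converge merely weakly-$*$ are $Q$, $E$, $S$ and the Laplacians. They enter linearly, with coefficients that converge almost everywhere and are locally uniformly bounded. So the map is continuous, and the Schauder--Tychonoff theorem gives a fixed point.

The resulting $u$ is a bounded solution of \eqref{TW}, and it is smooth by elliptic regularity. It does not vanish for $r\ge2$, $\re x\le d/2$. On $r\le2$ it is $O(q)$-close to $W$ in $C^1$, so it has exactly one zero there, of winding number $+1$. The mirror image of this zero has winding number $-1$.

At the fixed point $\|Q\|_\cY=O(q)$, so \eqref{z} gives $z=z_*+O(q)$. The formulae for the distance, speed and frequency follow from \eqref{nu}, \eqref{par} and \eqref{V}. For large $R$, the functions $e^{-(z-q)R}$ and $e^{-(z+q)R}$ are a supersolution and a subsolution of \eqref{AB}. Comparison gives $\log g=-(z+O(q))R$ at infinity, and hence the stated behaviour of the phase. This proves the theorem for $b=0$, and the appendix gives the general case. \qed

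\section{Conclusions}

Our results at the canonical separation are as follows.
\begin{enumerate}[(i)]
\item The centres of $N$ one-armed spirals obey \eqref{law}, with weights given by \eqref{weights}. This formal law has error $O(q^3\al)$, against $O(q^2\al)$ for \eqref{lead}.
\item By \eqref{pair}, like spirals repel. Opposite spirals attract for $\al d<z_*$ and repel for $\al d>z_*$.
\item It is a theorem that for every sufficiently small $q>0$, equation \eqref{CGL} has a travelling pair of opposite spirals at distance
\[
d_*=\tfrac12z_*\exp\Big(\frac\pi{2q}+\gamma-c_1-K_0(z_*)\Big)(1+O(q)).
\]
Restricted to a half-plane, it is a single spiral drifting at constant distance from a no-flux wall.
\end{enumerate}

For large $z$ both cases of \eqref{pair} reduce to $\dot d\sim2q^2\al K_1(z)$, in agreement with the charge-independent repulsion found in \cite{AKW}. For like spirals and small $z$ we get $\dot d\sim8q^2K_0(z)/d$. This matches the near-field law $\dot d\sim4q\cot(q\log d)/d$ of \cite{AC}. For opposite spirals and small $z$ the sign agrees with the near-field law, but the coefficient is twice as large. Such a pair translates, and our expansion needs $|V|\ll\al$, that is, $z\gg q$. We have not analysed the further transition at $z=O(q)$.

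The expectation in \cite{AC} that the radial velocity has one sign thus holds for like spirals and fails for opposite ones. Since $M'(z_*)>0$, the formal law predicts that the bound pair is unstable and separates approaching pairs from receding ones. There is therefore no conflict with the threshold for stable bound states in \cite{AKW}. We have not proved this instability, or the time-dependent law, for the partial differential equation.

\appendix
\section{Non-zero $b$}

We use a version for moving patterns of the known similarity transformation of the equation \cite{Hagan,AK}. Let $u$ solve \eqref{TW}, and put
\[
\omega'=\frac{\omega+qb^2|V|^2/4}{1-qb},\qquad\kappa^{-2}=1+b\omega'+\frac{b^2|V|^2}4,\qquad\Omega=\kappa^2\Big(\omega'+\frac{b|V|^2}2\Big).
\]
Direct substitution shows that
\begin{equation}\label{sim}
\psi=\kappa\,e^{i\Omega t+ibV\cdot y/2}u(y),\qquad y=\kappa(x-\kappa Vt),
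\end{equation}
solves \eqref{CGL}. For the solution of Section \ref{bound}, $\kappa-1$ is exponentially small and $\Omega=\omega(1+O(q))$. The extra phase is even and has gradient $O(q\al_*)$. The theorem therefore holds for every fixed $b$.

In the formal derivation, the outer equation becomes $(1-qb)h_t=\Delta h$, and we replace $\int\al^2dt$ by $\int\al^2dt/(1-qb)$. By \eqref{sim}, the factor $e^{-V\cdot x/2}$ in \eqref{hin} becomes $e^{-(1-qb)V\cdot x/2}$, while $B$ is unchanged. In both places $1-qb$ multiplies a term that is already a first correction. Hence the law \eqref{law} does not depend on $b$ to the order given.

\begin{thebibliography}{99}
\bibitem{ABS} M. Aguareles, I. Baldom\'a and T. M-Seara, A rigorous derivation of the asymptotic wavenumber of spiral wave solutions of the complex Ginzburg--Landau equation, arXiv:2306.02191.
\bibitem{AC} M. Aguareles and S. J. Chapman, Motion of spiral waves in the complex Ginzburg--Landau equation, arXiv:0901.1970. Journal version with T. Witelski: Physica D 239 (2010), 348--365.
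\bibitem{ACW08} M. Aguareles, S. J. Chapman and T. Witelski, Interaction of spiral waves in the complex Ginzburg--Landau equation, Phys. Rev. Lett. 101 (2008), 224101.
\bibitem{ACW20} M. Aguareles, S. J. Chapman and T. Witelski, Dynamics of spiral waves in the complex Ginzburg--Landau equation in bounded domains, arXiv:1909.13554.
\bibitem{AK} I. S. Aranson and L. Kramer, The world of the complex Ginzburg--Landau equation, Rev. Mod. Phys. 74 (2002), 99--143.
\bibitem{AKW} I. S. Aranson, L. Kramer and A. Weber, Theory of interaction and bound states of spiral waves in oscillatory media, Phys. Rev. E 47 (1993), 3231--3241.
\bibitem{Bik} V. N. Biktashev, Drift of a reverberator in an active medium due to interaction with boundaries, in \emph{Nonlinear Waves II}, Springer, 1989.
\bibitem{DFK} M. del Pino, P. Felmer and M. Kowalczyk, Minimality and nondegeneracy of degree-one Ginzburg--Landau vortex as a Hardy's type inequality, Int. Math. Res. Not. (2004), 1511--1527.
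\bibitem{DJM} M. del Pino, R. Juneman and M. Musso, Solvability for the Ginzburg--Landau equation linearized at the degree-one vortex, arXiv:2410.12646.
\bibitem{DKM} M. del Pino, M. Kowalczyk and M. Musso, Variational reduction for Ginzburg--Landau vortices, J. Funct. Anal. 239 (2006), 497--541.
\bibitem{Hagan} P. S. Hagan, Spiral waves in reaction-diffusion equations, SIAM J. Appl. Math. 42 (1982), 762--786.
\bibitem{Neu} J. C. Neu, Vortices in complex scalar fields, Physica D 43 (1990), 385--406.
\bibitem{PRiv} F. Pacard and T. Rivi\`ere, \emph{Linear and Nonlinear Aspects of Vortices}, Birkh\"auser, 2000.
\bibitem{PN} L. M. Pismen and A. A. Nepomnyashchy, On interaction of spiral waves, Physica D 54 (1992), 183--193.
\bibitem{PR} L. M. Pismen and J. D. Rodriguez, Mobility of singularities in the dissipative Ginzburg--Landau equation, Phys. Rev. A 42 (1990), 2471--2474.
\end{thebibliography}
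\end{document}
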